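\documentclass[11pt]{amsart}
\usepackage{mathtools,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\sgn}{sign}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\mg}{\mathfrak{m}}
\newcommand{\Be}{\mathrm{B}}

\begin{document}

\title[Nonlinear instability of surface waves]{Nonlinear instability of plasma-vacuum interfaces and amplification of Rayleigh waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

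\begin{abstract}
We prove that a flat, linearly stable interface between an ideal incompressible plasma and a vacuum is nonlinearly unstable. Every nonzero periodic irrotational plane perturbation fails to remain in a fixed neighborhood of the equilibrium in $H^6$. The growth is not confined to high derivatives: if a solution of initial size $\eps$ survives until time $C/\eps$, then its slope or its velocity reaches size $\eps^{2/3}$. We also show that Rayleigh waves in a nonlinearly elastic half-plane are amplified by a negative power of their initial size, even if shocks are allowed, for an explicit class of solids containing the Saint Venant-Kirchhoff materials. All of these results concern the exact equations. They rest on the pointwise positivity of a Hilbert transform commutator, used by Bauer-Kolev-Preston and Preston-Washabaugh for geodesics on the universal Teichm\"uller curve, which we extend to negative orders.
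\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the long-time behavior of small solutions of two systems that carry nondispersive surface waves. In both, the horizontal variable $x$ lies in $S^1=\mathbb{R}/2\pi\mathbb{Z}$. They are
\begin{itemize}
\item the plasma-vacuum interface problem of ideal incompressible magnetohydrodynamics,
\begin{equation}\label{PV}
\eta_t=G(\eta)\varphi,\qquad
\varphi_t=-\frac{\varphi_x^2}{2}+\frac{\big(G(\eta)\varphi+\eta_x\varphi_x\big)^2-\big(1+G(-\eta)\eta\big)^2}{2(1+\eta_x^2)}+p_0(t),
\end{equation}
\item and plane elastodynamics in $\Omega=S^1\times(0,\infty)$ with a traction-free boundary,
\begin{equation}\label{EL}
u_{tt}=\diver W'(\nabla u)\ \text{ in }\Omega,\qquad W'(\nabla u)\,\mathbf{n}=0\ \text{ on }\partial\Omega.
\end{equation}
\end{itemize}
In \eqref{PV} the plasma fills $\{y<\eta(t,x)\}$ and has velocity $\nabla\Phi$, where $\Phi$ is the bounded harmonic function with trace $\varphi$. The Dirichlet-Neumann operator is $G(\eta)\varphi=(\Phi_y-\eta_x\Phi_x)|_{y=\eta}$. The second equation is Bernoulli's law, with the pressure supplied by a harmonic vacuum field that is tangent to the interface and tends to $(1,0)$ as $y\to\infty$. We take $\eta$ and $\varphi$ of mean zero, which fixes $p_0(t)$. In \eqref{EL}, $u$ is the displacement and $W$ is the smooth stored energy of an isotropic solid with Lam\'e constants $\lambda\ge0$ and $\mu>0$.

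Constant magnetic fields perpendicular to the $(x,y)$ plane may be added on either side without changing \eqref{PV}. Consider any flat three-dimensional equilibrium whose plasma and vacuum fields are not collinear, and take the $x$ axis perpendicular to the plasma field. After rescaling time, \eqref{PV} describes an invariant family of perturbations of that equilibrium.

Non-collinearity is the standard stability condition for this problem. Under it, local well-posedness was proved by Secchi-Trakhinin \cite{ST} for compressible plasmas and by Sun-Wang-Zhang \cite{SWZ} for incompressible ones. The linearization of \eqref{PV} is $\eta_t=\Lambda\varphi$, $\varphi_t=-\Lambda\eta$, where $\Lambda=H\partial_x$ and $H(e^{ikx})=-i(\sgn k)e^{ikx}$, and it conserves every Sobolev norm. Small global solutions are known for related problems: see Wang-Xin \cite{WX} for a resistive plasma with surface tension, and Cai-Lei \cite{CL} for localized perturbations of a two-dimensional current-vortex sheet in a strong background field. To our knowledge it has remained open whether the ideal plasma-vacuum interface is stable for all time.

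For both systems, formal asymptotics describe a wave of size $\eps$ on the time scale $1/\eps$ by a nonlocal analogue of the Burgers equation. See Lardner \cite{Lar} and Hamilton-Il'insky-Zabolotskaya \cite{HIZ} for solids, Al\`\i-Hunter \cite{AH} and Secchi \cite{Sec} for plasmas, and Benzoni-Gavage-Coulombel \cite{BC} for the general structure. Hunter \cite{Hun} proved short-time existence for these amplitude equations, and computations indicate that their solutions become singular. Accurate approximate solutions were constructed in \cite{PC,WW}, and Coulombel-Williams \cite{CW} justified the approximation for elastic pulses on a short interval of the slow time. These results stop while the wave is still smooth and of size $O(\eps)$. They do not decide whether higher-order terms later arrest the steepening. Nor do they decide whether the wave then stays of size $O(\eps)$, as small solutions of a genuinely nonlinear pair of conservation laws do after shocks form \cite{GL}.

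Our main theorems answer these questions. By a solution of \eqref{PV} we mean one in $C([0,T],H^6)\cap C^1([0,T],H^5)$, and we measure its initial size by $\eps=\norm{\eta(0)}_{H^{-1}}+\norm{\varphi(0)}_{H^{-1}}$.

\begin{theorem}\label{main1}
There are constants $\delta_0,C>0$ such that if a solution of \eqref{PV} with $\eps>0$ satisfies $\norm{\eta(t)}_{H^6}+\norm{\varphi(t)}_{H^6}\le\delta_0$ on $[0,T]$, then $T\le C/\eps$. Thus the flat interface is the only solution that remains in this ball for all $t\ge0$. In particular it is unstable in $H^s$ for every $s\ge6$.
\end{theorem}

\begin{theorem}\label{main2}
There are constants $c,C>0$ such that every solution of \eqref{PV} on $[0,C/\eps]$ with $0<\eps\le1$ satisfies
\[
\sup_{0\le t\le C/\eps}\big(\norm{\eta_x(t)}_{L^\infty}+\norm{\varphi_x(t)}_{L^\infty}\big)\ge c\,\eps^{2/3}.
\]
\end{theorem}

For \eqref{EL} we allow shocks. Let $V(ky)e^{ik(x-c_Rt)}$, $k\ge1$, be the Rayleigh waves of the linearized problem, and set
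\[
E_c=\int_\Omega \tfrac12|u_t|^2+W(\nabla u)+c\,u_t\cdot u_x .
\]
We call $u$ an \emph{admissible solution} if it is Lipschitz, $(u_t,\nabla u)$ is weakly continuous in time with values in $L^2$, the identity $\frac{d}{dt}\int u_t\cdot v=-\int W'(\nabla u):\nabla v$ holds for all $v\in H^1(\Omega)$, and $E_0$ and $E_{c_R}$ never exceed their initial values. Classical solutions conserve every $E_c$. Small piecewise smooth solutions whose shocks dissipate energy are also admissible (Remark \ref{shocks}).

\begin{theorem}\label{main3}
Suppose that $W$ is a Saint Venant-Kirchhoff energy with $\lambda\ge0$ and $\mu>0$, or more generally that its kernel \eqref{kernel} satisfies condition \eqref{cond}. Then there is a $\kappa>0$ with the following property. For every nonzero smooth $u_0=2\Re\sum_{k\ge1}a_k^0V(ky)e^{ikx}$ there are $C,\eps_0>0$ such that, for $0<\eps<\eps_0$, no admissible solution of \eqref{EL} with $u(0)=\eps u_0$ and $u_t(0)=-\eps c_R\partial_xu_0$ satisfies
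\[
|u_t|+|\nabla u|\le\eps^{1-\kappa}\quad\text{on }[0,C/\eps]\times\Omega .
\]
\end{theorem}

So an arbitrarily weak sinusoidal surface wave, if it survives, is amplified by an arbitrarily large factor. This is consistent with experiments in which surface acoustic pulses steepen until the solid cracks \cite{LH}. We do not prove that solutions of \eqref{PV} or \eqref{EL} become singular. We expect that the slope and the strain grow to order one, where no perturbative argument applies. We also do not know whether Theorem \ref{main3} holds for solids that violate \eqref{cond}.

The method comes from Preston-Washabaugh \cite{PW}. Building on Bauer-Kolev-Preston \cite{BKP}, they showed that all solutions of the Wunsch equation blow up by combining the pointwise positivity of
\begin{equation}\label{Fdef}
F[\psi]=-\psi\psi_{xx}-H(\psi H\psi_{xx})
\end{equation}
with the choice of a point at which an auxiliary function is maximal. We find the same $F$ in \eqref{PV} after a normal form transformation in the sense of Shatah \cite{Sha}, and this gives Theorem \ref{main1}. However $F[\psi]$ is not controlled by the Lipschitz norm of $\psi$. For the other two theorems we therefore need an inequality of slightly negative order, which we prove at a global maximum (Theorem \ref{lower}). The use of the Mellin transform for such inequalities is due to C\'ordoba-C\'ordoba-Fontelos \cite{CCF}, and a related argument at a maximum appears in Silvestre-Vicol \cite{SV}.

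\section{Proof of the Main Theorems}

\subsection{A Normal Form and Proof of Theorem \ref{main1}}

A real function $f=\sum f_ke^{ikx}$ of mean zero is determined by its coefficients with $k\ge1$, and we define such functions by giving those coefficients. Since $\max f-f$ is nonnegative and has mean $\max f$, we have
\begin{equation}\label{coefmax}
|f_k|\le\max f .
\end{equation}
We write $\norm{f}_{A^0}=\sum_{k\in\mathbb Z}|f_k|$ and $\norm{f}_{A^1}=\norm{f_x}_{A^0}$. For a smooth real function $\sigma$ on $[0,1]$ with $\sigma(\tau)=\sigma(1-\tau)$, define
\begin{equation}\label{IJ}
I_\sigma(f,g)_k=\sum_{\substack{m+n=k\\ m,n\ge1}}mn\,\sigma\Big(\frac mk\Big)f_mg_n,\qquad
J_\sigma(f,g)_k=2\sum_{n\ge1}kn\,\sigma\Big(\frac n{k+n}\Big)f_{k+n}\overline{g_n},
\end{equation}
and $Q_\sigma(\psi)=I_\sigma(\psi,\psi)-J_\sigma(\psi,\psi)$. We drop the subscript when $\sigma\equiv1$.

We use the following identity from \cite{BKP}; see also \cite{PW}.

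\begin{theorem}[Bauer-Kolev-Preston]\label{BKPthm}
If $\psi$ is smooth and real with mean zero, then
$F[\psi]=2\sum_{n\ge1}(2n-1)\big|\sum_{m\ge n}\psi_me^{imx}\big|^2$.
\end{theorem}

The term $n=1$ alone gives $F[\psi]\ge\psi^2/2$. By \eqref{Fdef}, the $k$th Fourier coefficient of $F[\psi]$ is $2\sum_{n\ge1}n^2\psi_{k+n}\overline{\psi_n}$ for $k\ge0$. Comparing with \eqref{IJ}, we obtain
\begin{equation}\label{QF}
Q(\psi)=F[\psi]-\psi_x^2\ge\tfrac12\psi^2-\psi_x^2 .
\end{equation}
Since $I$ and $J$ are bounded from $A^1\times A^1$ to $A^0$, the resulting lower bound on $Q(\psi)$ holds for all $\psi\in A^1$.

\begin{proposition}\label{rewrite}
Let $(\eta,\varphi)$ solve \eqref{PV}, and set $R=\frac12(\varphi+H\eta)$ and $S=\frac12(\varphi-H\eta)$. Then
\begin{equation}\label{RS}
\begin{aligned}
f:=R_t+R_x&=Q(R)+I(S,S)+J(S,R)+\cE_R,\\
g:=S_t-S_x&=Q(S)+I(R,R)+J(R,S)+\cE_S .
\end{aligned}
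\end{equation}
If $\Theta=\norm{\eta}_{A^1}+\norm{\varphi}_{A^1}$ is small, then $f,g=O(\Theta^2)$ and $\cE_R,\cE_S=O(\Theta^3)$ in $A^0$. If $1<p<\infty$ and $\norm{\eta_x}_{L^\infty}+\norm{\varphi_x}_{L^\infty}\le\delta$ with $\delta$ small depending on $p$, then $f,g=O(\delta^2)$ and $\cE_R,\cE_S=O(\delta^3)$ in $L^p$.
\end{proposition}

\begin{proof}
We first recall the standard expansion of $G$. Cauchy's formula for the holomorphic function $\Phi_x-i\Phi_y$ says that $Z=\varphi_x-iG(\eta)\varphi$ satisfies $Z=-i\mathcal HZ$, where
\[
\mathcal H=(1+i\eta_x)\sum_{j\ge0}(-i)^jT_j,\qquad
T_jZ(x)=\frac1\pi\,\mathrm{p.v.}\!\int_{\mathbb R}\Big(\frac{\eta(x)-\eta(x-h)}h\Big)^jZ(x-h)\,\frac{dh}h .
\]
Taking imaginary parts gives $G(\eta)=(1-\Im\mathcal H)^{-1}(\Re\mathcal H)\partial_x$.

Write the difference quotient as $\int_0^1\eta_x(x-sh)\,ds$. Then $T_j$ is a multilinear multiplier in $(\eta_x,\dots,\eta_x,Z)$ whose symbol is $-i$ times an average of signs, so its norm on $A^0$ is at most $\norm{\eta}_{A^1}^j$. Calder\'on's theorem \cite{Cal,CMM} states that its norm on $L^p$ is at most $C_p^{j+1}\norm{\eta_x}_{L^\infty}^j$. (The periodic case follows from the case of the line, since for $j\ge1$ the part $|h|>\pi$ converges absolutely.) In either space we may therefore expand $G$ in a convergent power series, which begins
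\[
G(\eta)\varphi=\Lambda\varphi-(\eta\varphi_x)_x-\Lambda(\eta\Lambda\varphi)+\dots=\Lambda\varphi-J(\eta,\varphi)+\cdots .
\]

Note that $(\Lambda\psi)^2-\psi_x^2=2I(\psi,\psi)$. We estimate products by the algebra property of $A^0$, or by H\"older's inequality in $L^{2p}$. Up to cubic remainders of the stated size, \eqref{PV} becomes
\[
\eta_t=\Lambda\varphi-J(\eta,\varphi),\qquad
\varphi_t=-\Lambda\eta-J(\eta,\eta)+I(\varphi,\varphi)-I(\eta,\eta).
\]
In terms of $\zeta=H\eta$, for which $\zeta_k=-i\eta_k$, this reads
\[
\zeta_t+\varphi_x=-J(\zeta,\varphi),\qquad \varphi_t+\zeta_x=I(\varphi,\varphi)+I(\zeta,\zeta)-J(\zeta,\zeta).
\]
Substituting $\varphi=R+S$ and $\zeta=R-S$ gives \eqref{RS}.
\end{proof}

The terms that couple the two directions of propagation are nonresonant, and they can be removed without losing derivatives. Set
\begin{equation}\label{Ndef}
\cN(R,S)=\tfrac12\partial_x^{-1}I(S,S)+\tfrac12J(\partial_x^{-1}S,R),\qquad
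\tilde R=R-\cN(R,S),\qquad \tilde S=S+\cN(S,R).
\end{equation}
Under the linear flow $\dot R_k=-ikR_k$, $\dot S_k=ikS_k$, the operator $\partial_t+ik$ multiplies $S_mS_{k-m}$ by $2ik$, and it multiplies $S_{k+n}\overline{R_n}$ by $2i(k+n)$. Hence
\begin{equation}\label{normal}
\tilde R_t+\tilde R_x=Q(\tilde R)+\big[Q(R)-Q(\tilde R)\big]+\cE_R-\cN',
\end{equation}
where
\[
\cN'=\partial_x^{-1}I(g,S)+\tfrac12J(\partial_x^{-1}g,R)+\tfrac12J(\partial_x^{-1}S,f).
\]
The function $\tilde S$ satisfies the analogous equation, with $\tilde S_t-\tilde S_x$ on the left and leading term $Q(\tilde S)$ on the right.

\begin{proof}[Proof of Theorem \ref{main1}]
Let $L(t)=\sup_k\max(|R_k|,|S_k|)$. The symbols in \eqref{Ndef} have moduli $mn/(2k)$ and $kn/(k+n)$. Each is bounded by the smaller of its two input frequencies, while the output frequency is at most twice the larger one. Therefore
\[
\norm{\cN}_{A^1}\le C\Theta^2,\qquad \sup_k|\cN_k|\le C\Theta L,\qquad \norm{\cN'}_{A^0}\le C\Theta^3 .
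\]
By \eqref{normal} and \eqref{QF},
\[
\tilde R_t+\tilde R_x+\tilde R_x^2\ge\tfrac12\tilde R^2-C\Theta^3,\qquad
\tilde S_t-\tilde S_x+\tilde S_x^2\ge\tfrac12\tilde S^2-C\Theta^3 .
\]
Let $M(t)$ be the larger of $\max\tilde R$ and $\max\tilde S$. This function is Lipschitz, and evaluating at a point where it is attained gives $M'\ge\frac12M^2-C\Theta^3$ for almost every $t$.

By \eqref{coefmax} we have $L\le M+C\Theta L$, so $L\le2M$ if $\delta_0$ is small. Splitting the Fourier series at frequency $N$ gives $\Theta\le C(LN^2+\delta_0N^{-4})$. Choosing $N^6=\delta_0/L$, we get $\Theta^3\le C\delta_0L^2\le4C\delta_0M^2$. Thus $M'\ge M^2/4$ when $\delta_0$ is small. Since $M$ is finite on $[0,T]$, we conclude that $T\le4/M(0)\le8/L(0)\le C/\eps$.
\end{proof}

\subsection{The Lower Bound on $Q_\sigma$}

Put $\rho=9/20$. For a real kernel $\sigma(\tau)=\sum_{j\ge0}\sigma_j\tau^j(1-\tau)^j$, let $\mg(\sigma)=\sigma_0-\sum_{j\ge1}\rho^j|\sigma_j|$. Our condition on a kernel is
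\begin{equation}\label{cond}
\sum_{j\ge1}\rho^j|\sigma_j|<|\sigma_0| .
\end{equation}
Since $\rho>1/4$, such a kernel is analytic on $[0,1]$.

\begin{theorem}\label{lower}
Suppose $\sigma_0=1$ and \eqref{cond} holds. Then there are $b\in(0,\frac18]$ and $c_0>0$ with the following property. If $\psi\in A^1$ has mean zero and $w=\Lambda^{-2b}\psi$ attains its maximum at $x_0$, then
\[
\Lambda^{-2b}Q_\sigma(\psi)(x_0)\ge c_0\,w(x_0)^2 .
\]
\end{theorem}

The number $\rho$ comes from some elementary bounds on Euler's beta function $\Be$. For $\xi\in\mathbb R$ write $s=\xi^2$ and $\vartheta=\pi\xi/2$, and set
\begin{gather*}
X_j=\frac{1+s}2\,\Be(j+i\xi,j-i\xi)=\frac{1+s}2\,\Be(j,j)\prod_{n\ge j}\Big(1+\frac s{n^2}\Big)^{-1},\\
Y_j=(1+s)\Re\Be(j+i\xi,j+2).
\end{gather*}

\begin{proposition}\label{beta}
We have $0\le X_1-Y_1\le\rho$ and $(X_1+Y_1-\rho)\,\vartheta\tanh\vartheta\le\rho$. For $j\ge2$ we have $X_j+|Y_j|\le\rho^j$.
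\end{proposition}

\begin{proof}
Since $\sum_{n\ge2}n^{-2}<1$ and $\sum_{n\ge4}n^{-2}>\frac14$, we have
\[
\frac{1-s}2\le X_1\le\frac{72}{(4+s)^2(9+s)},\qquad\text{while}\qquad Y_1=\frac{12(1-s)}{(4+s)(9+s)} .
\]
Together with $X_1>0$ this gives $X_1\ge Y_1$. After clearing denominators, $X_1-Y_1\le\rho$ follows from $(s-6)^2(3s+7)+20>0$. Also
\[
X_1+Y_1\le\frac{12(2-s)(5+s)}{(4+s)^2(9+s)}\le\frac5{12}\max(2-s,0),
\]
and $\vartheta\tanh\vartheta\le\frac52s$. The second claim follows because $\frac52s(\frac{23}{60}-\frac5{12}s)\le\frac14$.

For $j=2$ we have $X_2=\frac{1+s}6X_1\le\frac1{9+s}$, since $12(1+s)\le(4+s)^2$. Moreover
\[
|Y_2|\le\frac{6(1+s)}{\sqrt{(4+s)(9+s)(16+s)(25+s)}}\le\frac{6(1+s)}{s^2+27s+120}.
\]
The sum of these bounds is at most $\rho^2$ if $81s^3+116s^2-5397s+17880\ge0$. Since $s^3\ge48s-128$, this cubic is at least $116s^2-1509s+7512$, which has negative discriminant.

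For $j\ge3$ we use $(1+s)(1+s/L)^{-2}\le L^2/(4L-4)$, valid for $L>1$. Separating even and odd $n$ shows that $\prod_{n\ge j}(1+s/n^2)\ge(1+\frac s{2j+2})^2$. Hence
\[
X_j\le\frac{(j+1)^2}{2(2j+1)}\Be(j,j)=(j+1)\Be(j,j+2).
\]
Next let $L=(3j+1)^2/(j+2)\le9j-7$. The inequality of the means and Bernoulli's inequality give
\[
\frac{\Be(j,j+2)}{|\Be(j+i\xi,j+2)|}=\prod_{n=j}^{2j+1}\Big(1+\frac s{n^2}\Big)^{1/2}\ge\Big(1+\frac{4s}{(3j+1)^2}\Big)^{(j+2)/2}\ge\Big(1+\frac sL\Big)^2 ,
\]
so $|Y_j|\le\frac{L+2}4\Be(j,j+2)$. Altogether $X_j+|Y_j|\le\frac{13j-1}4\Be(j,j+2)$. For $j=3$ this equals $19/210<\rho^3$, and the ratio of consecutive bounds is less than $\frac{51}{38}\cdot\frac14<\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
We may take $x_0=0$. Let $\mathcal Q=\Lambda^{-2b}Q_\sigma(\psi)(0)$, and write $m\psi_m=p_m+iq_m$ with $p_m,q_m$ real. With $r=\min(m,n)/\max(m,n)$, formula \eqref{IJ} gives
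\[
\mathcal Q=2\sum_{m,n\ge1}(mn)^{-b}\,r^b\big[k_+(r)p_mp_n+k_-(r)q_mq_n\big],
\]
where
\[
k_\pm(r)=\pm(1+r)^{-2b}\sigma\Big(\frac r{1+r}\Big)-(1-r)^{1-2b}\sigma(r).
\]
Put $r=e^{-|\ell|}$ and $z=b+i\xi$. The Fourier transform of $r^bk_\pm(r)$ in $\ell$ is
\[
E_\pm(\xi)=2\Re\int_0^1k_\pm(r)\,r^{z-1}\,dr .
\]

We first find $E_\pm$ for large $\xi$. By the symmetry of $\sigma$, the first term of $r^bk_\pm$ is the smooth function $\pm(2\cosh\frac\ell2)^{-2b}\sigma(1/(1+e^{\ell}))$. For a suitable bounded constant $c_b$, the function $r^bk_\pm+|\ell|^{1-2b}(1+c_b|\ell|)e^{-|\ell|}$ therefore has its third derivative bounded in $L^1(\mathbb R)$, uniformly for $0<b\le\frac18$. The transform of $|\ell|^ae^{-|\ell|}$ is $2\Gamma(1+a)\Re(1-i\xi)^{-1-a}$. Hence, uniformly in $b$,
\begin{equation}\label{large}
E_\pm(\xi)=2\Gamma(2-2b)\cos(\pi b)\,|\xi|^{2b-2}\big(1+O(|\xi|^{-1})\big)\qquad\text{as }|\xi|\to\infty .
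\end{equation}
In particular $E_\pm$ is integrable, and Fourier inversion gives
\[
\mathcal Q=\frac1\pi\int_{\mathbb R}E_+|\mathsf P|^2+E_-|\mathsf Q|^2\,d\xi,\qquad
\mathsf P=\sum p_mm^{-b+i\xi},\quad \mathsf Q=\sum q_mm^{-b+i\xi}.
\]

This form is not positive, since $E_-(0)<0$, and we must use the fact that the maximum is global. Let $f_+$ and $f_-$ be the even and odd parts of $w(0)-w(h)$. That function is nonnegative, so
\begin{equation}\label{evenodd}
|f_-|\le f_+ .
\end{equation}
Using $w'(0)=0$, we can write
\[
f_+(h)=2\sum m^{-1-2b}p_m(1-\cos mh),\qquad f_-(h)=2\sum m^{-1-2b}q_m(\sin mh-mh).
\]
The Mellin transforms $\hat f_\pm(\xi)=\int_0^\infty f_\pm(h)h^{-2-z}\,dh$ may be computed term by term, and the classical integrals give
\[
\hat f_+=\frac{\pi\,\mathsf P}{\Gamma(2+z)\cos(\pi z/2)},\qquad \hat f_-=-\frac{\pi\,\mathsf Q}{\Gamma(2+z)\sin(\pi z/2)} .
\]
Thus $\mathcal Q=\pi^{-3}\int K_+|\hat f_+|^2+K_-|\hat f_-|^2\,d\xi$, where
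\[
K_+=|\Gamma(2+z)\cos(\pi z/2)|^2E_+,\qquad K_-=|\Gamma(2+z)\sin(\pi z/2)|^2E_- .
\]

Now let $b\to0$. Both $k_+$ and $k_-+2$ are $O(r)$, uniformly in $b$. The constant $-2$ contributes $-4b/|z|^2$ to $E_-$, and after multiplication by $|\sin(\pi z/2)|^2$ this tends to zero locally uniformly in $\xi$. At $b=0$, the term $\sigma_0=1$ contributes $r$ to both $k_+$ and $k_-+2$. The term $\tau^j(1-\tau)^j$ contributes $2(\pm X_j-Y_j)/(1+s)$ to $E_\pm$. Since $|\Gamma(2+i\xi)|^2=(1+s)\vartheta/(\sinh\vartheta\cosh\vartheta)$, the functions $K_\pm$ converge locally uniformly to
\[
K_+^0=2\vartheta\coth\vartheta\Big[1+\sum_{j\ge1}\sigma_j(X_j-Y_j)\Big],\qquad
K_-^0=2\vartheta\tanh\vartheta\Big[1-\sum_{j\ge1}\sigma_j(X_j+Y_j)\Big].
\]

Let $\mg=\mg(\sigma)>0$ and $\nu=2\rho\max(\sigma_1,0)$. We apply Proposition \ref{beta}, noting that $X_1+Y_1\ge Y_1-X_1\ge-\rho$. If $\sigma_1\le0$, both brackets are at least $\mg$. If $\sigma_1>0$, the first is at least $\mg+\rho\sigma_1$ and the second is at least $\sigma_1(\rho-X_1-Y_1)$. In either case $K_+^0\ge\nu+2\mg$ and $K_-^0\ge-\nu$.

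By \eqref{large} and Stirling's formula, $K_\pm\to+\infty$ as $|\xi|\to\infty$, uniformly in $b$. We can therefore fix $b>0$ so small that $K_+\ge\nu+\frac32\mg$ and $K_-\ge-\nu-\frac12\mg$ on all of $\mathbb R$. Plancherel's theorem and \eqref{evenodd} then give
\[
\mathcal Q\ge\frac{2\mg}{\pi^2}\int_0^\infty f_+(h)^2\,h^{-3-2b}\,dh .
\]
Finally $\int_0^\pi f_+\,dh=\pi w(0)$, because $w$ has mean zero. The Cauchy-Schwarz inequality completes the proof.
\end{proof}

\begin{corollary}\label{riccati}
Let $\sigma$, $b$, $c_0$ be as in Theorem \ref{lower}. Let $\psi\colon[0,T]\to A^1$ be Lipschitz with mean zero, and set $M(t)=\max\Lambda^{-2b}\psi(t)$. Suppose that $M(0)>0$ and that, for some constant $c$ and almost every $t$,
\[
\norm{\Lambda^{-2b}\big(\psi_t+c\psi_x-Q_\sigma(\psi)\big)}_{L^\infty}\le\tfrac12c_0M(0)^2 .
\]
Then $T<2/(c_0M(0))$.
\end{corollary}

\begin{proof}
Evaluating at a maximum point gives $M'\ge c_0M^2-\frac12c_0M(0)^2$ almost everywhere. So $M$ increases and $M'\ge\frac12c_0M^2$, while $M(T)$ is finite.
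\end{proof}

\subsection{The Upper Bound on $Q_\sigma$ and Proof of Theorem \ref{main2}}

Let $P_N$, $N=1,2,4,\dots$, be smooth Littlewood-Paley projections, and set $\norm{f}_{(\gamma)}=\sup_NN^\gamma\norm{P_Nf}_{L^\infty}$. The operator $H$ is bounded in these norms, and for $f$ of mean zero we have
\begin{equation}\label{embed}
\norm{f}_{(1)}\le C\norm{f_x}_{L^\infty},\qquad \norm{f}_{(-1/p)}\le C\norm{f}_{L^p},\qquad \norm{\Lambda^{-2b}f}_{L^\infty}\le C\norm{f}_{(-b)} .
\end{equation}

\begin{proposition}\label{upper}
If $\gamma_1,\gamma_2<1$, then $\norm{I_\sigma(f,g)}_{(\gamma_1+\gamma_2-2)}\le C\norm{f}_{(\gamma_1)}\norm{g}_{(\gamma_2)}$. The same bound holds for $J_\sigma$ if $\gamma_2<1<\gamma_1+\gamma_2$.
\end{proposition}

\begin{proof}
Localize the output, $f$, and $g$ to frequencies $k\sim N$, $m\sim N_1$, and $n\sim N_2$. For $I_\sigma$ only $N_1,N_2\lesssim N$ contribute. For $J_\sigma$, where $m=k+n$, only $N,N_2\lesssim N_1$ contribute.

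Extend $\sigma$ smoothly to $\mathbb R$. The localized symbol, divided by $N_1N_2$ in the first case and by $NN_2$ in the second, is a smooth compactly supported function of $(k/N,m/N_1,n/N_2)$ with uniformly bounded derivatives. Writing it as a Fourier integral expresses the operator as an absolutely convergent superposition of products of translates of $P_{N_1}f$ and $P_{N_2}g$. It remains to observe that
\[
\sum_{N_1,N_2\lesssim N}N_1^{1-\gamma_1}N_2^{1-\gamma_2}\qquad\text{and}\qquad \sum_{N_1\gtrsim N}\ \sum_{N_2\lesssim N_1}NN_1^{-\gamma_1}N_2^{1-\gamma_2}
\]
are $O(N^{2-\gamma_1-\gamma_2})$ under the respective hypotheses.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Take $b$ from Theorem \ref{lower} with $\sigma\equiv1$, and let $a=b/4$. Suppose that $\norm{\eta_x}_{L^\infty}+\norm{\varphi_x}_{L^\infty}\le\delta:=c\,\eps^{2/3}$ on $[0,T]$, where $c$ is small. By \eqref{embed} and Proposition \ref{rewrite} with $p=1/a$,
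\[
\norm{(R,S)}_{(1-a)}\le C\delta,\qquad \norm{(f,g)}_{(-a)}\le C\delta^2,\qquad \norm{(\cE_R,\cE_S)}_{(-a)}\le C\delta^3 .
\]
Proposition \ref{upper} then gives
\[
\norm{\cN}_{(1-2a)}\le C\delta^2,\qquad \norm{\cN'}_{(-2a)}\le C\delta^3,\qquad \norm{Q(R)-Q(\tilde R)}_{(-4a)}\le C\delta^3 .
\]
By \eqref{normal} and \eqref{embed} we obtain
\[
\norm{\Lambda^{-2b}\big(\tilde R_t+\tilde R_x-Q(\tilde R)\big)}_{L^\infty}\le C\delta^3=Cc^3\eps^2,
\]
and likewise for $\tilde S$.

Since $2b<\frac12$, inequality \eqref{coefmax} implies $\norm{\psi}_{H^{-1}}\le C\max\Lambda^{-2b}\psi$. So at $t=0$ one of $\Lambda^{-2b}\tilde R$ and $\Lambda^{-2b}\tilde S$ has maximum at least $2c_1\eps-C\delta^2\ge c_1\eps$, where $c_1>0$ does not depend on $c$. If $c$ is small enough, Corollary \ref{riccati} applies and gives $T<2/(c_0c_1\eps)$.
\end{proof}

\subsection{The Kernel of an Isotropic Solid}

Write $W=W_2+W_3+O(|\nabla u|^4)$, with $W_j$ homogeneous of degree $j$. In terms of the Green strain $\mathsf E$ and the Landau constants $\mathcal A,\mathcal B,\mathcal C$,
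\[
W=\tfrac\lambda2(\tr\mathsf E)^2+\mu\tr\mathsf E^2+\tfrac{\mathcal A}3\tr\mathsf E^3+\mathcal B\tr\mathsf E\,\tr\mathsf E^2+\tfrac{\mathcal C}3(\tr\mathsf E)^3+O(|\mathsf E|^4).
\]
The Saint Venant-Kirchhoff energy consists of the first two terms. Put $d=\diver u$, $\omega=\partial_xu_2-\partial_yu_1$, and $e=(\partial_xu_1-\partial_yu_2,\ \partial_yu_1+\partial_xu_2)$. Expanding gives
\begin{equation}\label{W3}
W_3=\ell_0\,d^3+\ell_1\,d\,\omega^2+\ell_2\,d\,(e\cdot e),
\end{equation}
with $\ell_0=\frac{\lambda+\mu}4+\frac{\mathcal A}{12}+\frac{\mathcal B}2+\frac{\mathcal C}3$, $\ell_1=\frac{\lambda+\mu}4$, and $\ell_2=\frac{\lambda+3\mu}4+\frac{\mathcal A}4+\frac{\mathcal B}2$.

We recall the classical linear theory \cite{Ach}. On the Fourier mode $k\ge1$, the self-adjoint operator of linear elasticity has one simple eigenvalue $c_R^2k^2<\mu k^2$, and the rest of its spectrum lies in $[\mu k^2,\infty)$. The numbers $\alpha=(1-c_R^2/(\lambda+2\mu))^{1/2}$ and $\beta=(1-c_R^2/\mu)^{1/2}$ satisfy $(1+\beta^2)^2=4\alpha\beta$. The eigenfunction is $V_k=V(ky)e^{ikx}$, where $\norm{V}_{L^2}=1$ and $V$ is a positive multiple of
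\begin{equation}\label{mode}
\big(ie^{-\alpha y}-i\sqrt{\alpha\beta}\,e^{-\beta y},\ \sqrt{\alpha/\beta}\,e^{-\beta y}-\alpha e^{-\alpha y}\big).
\end{equation}
Let $\chi=\alpha/\beta$, so that $\beta=\sqrt\chi-\sqrt{\chi-1}$. As $\lambda/\mu$ increases from $0$ to $\infty$, the number $\alpha$ increases from $0.786\ldots$ to $1$, and $\chi$ increases from $1.618\ldots$ to $3.38\ldots$.

Write $\nabla V_k=kD(ky)e^{ikx}$, and let $\mathsf W$ be the symmetric trilinear form associated with $W_3$. The \emph{kernel} of the material (compare \cite{BC}) is
\begin{equation}\label{kernel}
\varsigma(\tau)=3\int_0^\infty\mathsf W\big(D(\tau y),D((1-\tau)y),\overline{D(y)}\big)\,dy .
\end{equation}

\begin{proposition}\label{SVK}
The kernel $\varsigma$ is real. It satisfies \eqref{cond} for every Saint Venant-Kirchhoff material with $\lambda\ge0$ and $\mu>0$.
\end{proposition}

\begin{proof}
For the mode \eqref{mode}, omitting the factor $e^{ix}$, we have
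\begin{gather*}
d=-(1-\alpha^2)e^{-\alpha y},\qquad \omega=2i\sqrt{\alpha(\alpha-\beta)}\,e^{-\beta y},\\
e_1=(1+\beta^2)e^{-\beta y}-(1+\alpha^2)e^{-\alpha y},\qquad e_2=2i\alpha(e^{-\beta y}-e^{-\alpha y}).
\end{gather*}
Set
\[
q=\frac{(\chi-1)^2}{2(\chi+1)},\qquad g_q=\frac{q\tau(1-\tau)}{1+q\tau(1-\tau)},\qquad
h=\frac{(1+\alpha^2)(1+\beta^2)(3\chi+1)}{\alpha^2(\chi+1)} .
\]
Integrating the exponentials in \eqref{kernel} shows that $\varsigma$ is a positive multiple of $-\alpha(1-\alpha^2)\sum_i\ell_i\Sigma_i$, where
\begin{equation}\label{Sigmas}
\begin{gathered}
\Sigma_0=\frac{3(1-\alpha^2)^2}{2\alpha^2},\qquad \Sigma_1=2(\chi-1)\Big(1-\frac{\chi+3}{\chi+1}\,g_q\Big),\\
\Sigma_2=\Sigma_2(0)-2(\chi+3)\,g_q+h\,g_{q/\chi},\\
\alpha\Sigma_2(0)=\int_0^\infty e_1^2+|e_2|^2-2(\alpha^2-\beta^2)\,e_1e^{-\alpha y}\,dy .
\end{gathered}
\end{equation}
In particular $\varsigma$ is real.

We have $\int|e_2|^2=4\alpha q$. Minimizing over the coefficient of $e^{-\alpha y}$ gives $\int e_1^2\ge4\alpha q/(\chi+1)$. Also $\int e_1e^{-\alpha y}=\frac{2\sqrt{\alpha\beta}}{\alpha+\beta}-\frac{1+\alpha^2}{2\alpha}\le0$. Hence $\Sigma_2(0)\ge4q+4q/(\chi+1)$. From $2\alpha\le1+\alpha^2\le2$ we get
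\[
\frac{4(3\chi+1)}{\sqrt\chi\,(\chi+1)}\le h\le\frac{12}{\alpha\sqrt\chi}<2\chi(\chi+3).
\]
So for $j\ge1$ the $j$th coefficient of $\Sigma_2$ has modulus $q^j\big(2(\chi+3)-h\chi^{-j}\big)$. Summing geometric series, we find $\mg(\Sigma_1)=q\,m_1(\chi)$ and $\mg(\Sigma_2)\ge q\,m_2(\chi)$, where
\begin{align*}
m_1&=\frac{4(\chi+1)}{\chi-1}-\frac{2\rho(\chi-1)(\chi+3)}{(\chi+1)(1-\rho q)},\\
m_2&=4+\frac4{\chi+1}-\frac{2\rho(\chi+3)}{1-\rho q}+\frac{4\rho(3\chi+1)}{\chi^{3/2}(\chi+1)} .
\end{align*}

For a Saint Venant-Kirchhoff material all the $\ell_i$ are positive, and
\[
\frac{\ell_2}{\ell_1}=\frac{\lambda+3\mu}{\lambda+\mu}=\frac{2-\alpha^2-\beta^2}{\alpha^2-\beta^2}.
\]
This ratio, $m_1$, and $m_2$ are all decreasing in $\chi$. Evaluating at endpoints gives the following bounds.
\[
\begin{array}{c|ccc}
 &\chi\le3&3\le\chi\le3.2&3.2\le\chi\le3.4\\ \hline
m_1\ge&4.51&3.68&2.87\\
m_2\ge&-1.11&-1.79&-2.53\\
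\ell_2/\ell_1\le&3&1.23&1.11
\end{array}
\]
In each column $\ell_1m_1+\ell_2m_2>0$. Since $\mg$ is superadditive and $\Sigma_0$ is a positive constant, $\mg(\sum\ell_i\Sigma_i)>0$.
\end{proof}

\begin{remark}
Formula \eqref{Sigmas} makes \eqref{cond} an explicit open condition on the five elastic constants. It holds whenever $|\mathcal C|$ is large with the other four fixed. As an illustration, the values $(\lambda,\mu,\mathcal A,\mathcal B,\mathcal C)=(111,82,-708,-282,-179)$, typical of a steel in GPa, give $\sum_{j\ge1}\rho^j|\varsigma_j|\approx0.87\,|\varsigma_0|$. The values $(16,31,-44,93,27)$, typical of fused quartz, give about $0.34\,|\varsigma_0|$.
\end{remark}

\subsection{Proof of Theorem \ref{main3}}

A solid also carries waves in its interior, so we cannot reduce \eqref{EL} to the boundary. We use instead the fact that Rayleigh waves are slower than all the others. Because of this, $E_{c_R}$ controls the distance from the space of right-moving Rayleigh waves.

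\begin{proof}[Proof of Theorem \ref{main3}]
By Proposition \ref{SVK} we may assume that $\varsigma$ satisfies \eqref{cond}. Let $\sigma=\varsigma/\varsigma(0)$, take $b$ from Theorem \ref{lower}, and set $\kappa=b/25$. Suppose that $u$ is an admissible solution with the given data and that $|u_t|+|\nabla u|\le\delta:=\eps^{1-\kappa}$ on $[0,T]\times\Omega$. Korn's inequality and the bound on $E_0$ give $\norm{u_t}_{L^2}+\norm{\nabla u}_{L^2}\le C\eps\le C\delta$.

Decompose $u=u^R+v$, where
\[
u^R=2\Re\sum_{k\ge1}a_kV_k,\qquad a_k=\frac k{2\pi}\int_\Omega u\cdot\overline{V_k}.
\]
The quadratic part of $E_{c_R}$ is
\[
\tfrac12\norm{u_t+c_Ru_x}_{L^2}^2+\int_\Omega W_2(\nabla u)-\tfrac12c_R^2|u_x|^2 ,
\]
and it vanishes at $t=0$. By the description of the spectrum above, the last integral is unchanged when $u$ is replaced by $v$, and it is at least $(1-c_R^2/\mu)\int W_2(\nabla v)$. The rest of $E_{c_R}$ is $O(\delta^3)$. Using Korn's inequality again, we get
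\begin{equation}\label{close}
\norm{u_t+c_Ru_x}_{L^2}+\norm{\nabla v}_{L^2}\le C\delta^{3/2}\qquad\text{on }[0,T].
\end{equation}

Testing the equation with $\overline{V_k}$ gives
\[
\ddot a_k+c_R^2k^2a_k=-k\,n_k,\qquad n_k=\frac1{2\pi}\int_\Omega(W'-W_2')(\nabla u):\nabla\overline{V_k}.
\]
Since $|\nabla V_k|\le Ck$, estimate \eqref{close} lets us replace $(W'-W_2')(\nabla u)$ by $W_3'(\nabla u^R)$ with an error $O(k\delta^{5/2})$. By \eqref{kernel} and the reality of $\varsigma$, this means
\begin{equation}\label{nk}
n_k=I_\varsigma(a,a)_k+J_\varsigma(a,a)_k+O(k\delta^{5/2}).
\end{equation}

The right-moving amplitude $A_k=\frac12\big(a_k+i\dot a_k/(c_Rk)\big)$ is Lipschitz in time and satisfies $\dot A_k+ic_RkA_k=-in_k/(2c_R)$. By \eqref{close} and Bessel's inequality, $\sum k|A_k-a_k|^2\le C\delta^3$ and $\sum k|a_k|^2\le C\delta^2$. The Cauchy-Schwarz inequality bounds both sums in \eqref{IJ} by $Ck\norm{f}_{H^{1/2}}\norm{g}_{H^{1/2}}$, so we may replace $a$ by $A$ in \eqref{nk}. Setting $\psi_k=-i\varsigma(0)A_k/(2c_R)$, we arrive at
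\begin{equation}\label{approx}
\dot\psi_k+ic_Rk\psi_k=Q_\sigma(\psi)_k+O(k\delta^{5/2}).
\end{equation}

Next we use the pointwise bound on $u_t$ and $\nabla u$. The number $k\psi_k$ is a constant multiple of $\int_0^\infty(u_t-c_Ru_x)_k(y)\cdot k\overline{V(ky)}\,dy$. When smoothly localized to $k\sim N$, the multiplier $k\overline{V(ky)}$ has a convolution kernel whose $L^1(S^1)$ norm is at most $CNe^{-Ny/C}$. Integrating in $y$ gives $\norm{\psi}_{(1)}\le C\delta$.

Let $\Pi=\sum_{N'\le N}P_{N'}$ with $N\sim\delta^{-1/5}$. Then $\norm{\psi-\Pi\psi}_{(1-b/2)}\le C\delta N^{-b/2}$. Proposition \ref{upper} with $\gamma_1=\gamma_2=1-b/2$ gives
\[
\norm{\Lambda^{-2b}(1-\Pi)Q_\sigma(\psi)}_{L^\infty}+\norm{\Lambda^{-2b}\big(Q_\sigma(\psi)-Q_\sigma(\Pi\psi)\big)}_{L^\infty}\le C\delta^2N^{-b/2}.
\]
Summing the errors in \eqref{approx} over $k\lesssim N$, we obtain
\[
\norm{\Lambda^{-2b}\big((\partial_t+c_R\partial_x)\Pi\psi-Q_\sigma(\Pi\psi)\big)}_{L^\infty}\le C\delta^2N^{-b/2}+C\delta^{5/2}N^2\le C\delta^{2+b/10}.
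\]
The right side is $o(\eps^2)$, because $(1-\kappa)(2+b/10)>2$. On the other hand $A_k(0)=\eps a_k^0$, so \eqref{coefmax} gives $\max\Lambda^{-2b}\Pi\psi(0)\ge c_1\eps$ for small $\eps$, with $c_1>0$ depending on $u_0$ and $W$. Corollary \ref{riccati}, applied to $\Pi\psi$, now yields $T<2/(c_0c_1\eps)$.
\end{proof}

\begin{remark}\label{shocks}
Consider a shock with unit normal $n$ and speed $s$. The jump conditions are $[\nabla u]=a\otimes n$, $[u_t]=-sa$, and $[W']n=s^2a$. Let $\Delta=[W]-\langle W'\rangle:[\nabla u]$, where $\langle\cdot\rangle$ is the average of the two sides. A direct computation shows that, per unit length, the shock changes $E_c$ at the rate $-(s-cn_1)\Delta$. If $|\nabla u|\le\delta$ with $\delta$ small, then $s^2\ge\mu-C\delta>c_R^2$, so $s-c_Rn_1$ has the sign of $s$. Thus a small shock that dissipates $E_0$ also dissipates $E_{c_R}$. In particular the formation of ordinary shocks cannot prevent the amplification in Theorem \ref{main3}.
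\end{remark}

\end{document}
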